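# Power laws and prescribed slow rates of quantum ergodicity in Euclidean billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Expectation values in the eigenstates of an ergodic billiard are believed to approach their classical mean like a power of the energy, unless exceptional eigenfunctions slow them down. We prove that both behaviours occur. Every $C^1$ Jordan domain is a $C^1$ limit of ergodic billiards with $C^{1,\beta}$ boundary whose rate of quantum ergodicity is $O(E^{-\alpha})$, where $\alpha,\beta>0$ are absolute constants. For any prescribed slowly decreasing $\omega(E)\to0$ we also construct an ergodic billiard whose rate lies between $c\,\omega(E)$ and $C\,\omega(E^\kappa)$ at all large energies. Thus no rate holds for all ergodic planar billiards, and every negative power of $\ln E$ is, up to constants, the exact rate of one of them. The billiards are limits of polygons with sparse, randomly chosen grooves.

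## 1 Introduction

A basic problem of quantum chaos is to find out how classical ergodicity shows in the eigenfunctions. The quantum ergodicity theorem [3–7] says that almost all expectation values $\langle\psi_n,A\psi_n\rangle$ approach the mean $\bar a$ of the classical observable $a$. It gives no error term. The size of the error is measured by

$$S_m(E,A)=\frac1{N(E)}\sum_{E_n\le E}\big|\langle\psi_n,A\psi_n\rangle-\bar a\big|^m ,\qquad m\ge1,$$

where $N(E)$ counts the eigenvalues $E_n\le E$.

Bäcker, Schubert and Stifter [1] studied these quantities for Euclidean billiards and reached two conclusions. First, their numerical data support a power law, with exponent $1/4$ for $S_1$ once exceptional states are removed. Second, exceptional states can dominate the rate. From a semiclassical count of bouncing ball modes [2] they inferred that for every $\delta>0$ some ergodic billiard has $S_1$ at least of order $E^{-\delta}$. The first conclusion is numerical, and the second rests on an adiabatic approximation.

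In this paper we prove a version of each. We construct what appear to be the first ergodic Euclidean billiards with a proven power law. We also construct ergodic billiards in which the rate is slower than any prescribed function. For logarithmic rates the upper and lower bounds match. The tables are built for this purpose, and their boundaries are not piecewise $C^\infty$. Our exponent is positive but very small.

The usual obstacle to a power law is exponential instability, which confines semiclassical arguments to times of order $\ln E$. We avoid it with a boundary that looks like a polygon at every energy, so that wave packets can be followed for a time which is a power of $E$. The main task is to make a polygon nearly ergodic within such a time by a very small change of its boundary.

Section 2 reviews what is known, states the two theorems, and reduces the quantum rate to a classical property of polygons. Section 3 establishes that property and constructs the billiards. A summary follows, and two technical estimates are proved in the appendix.

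## 2 Quantum ergodicity

Let $\Omega\subset\mathbb R^2$ be a bounded domain. We use units $\hbar=2m=1$. The $\psi_n$ are any orthonormal basis of Dirichlet eigenfunctions, $-\Delta\psi_n=E_n\psi_n$, extended by zero. The billiard flow $\Phi_t$ has unit speed and acts on $\Omega\times S^1$ with Liouville measure $dq\,dv$.

In each construction all domains contain a fixed disc and lie well inside a fixed square $\mathcal B$. Constants $c,C>0$ may depend on these and on the observable. All exponents are absolute.

### 2.1 Observables and phase space densities

An *observable* is an operator of one of the three kinds considered in [1]:

- (i) a polyhomogeneous pseudodifferential operator of order zero whose kernel has compact support in $\Omega\times\Omega$;
- (ii) multiplication by $\chi_D(q)$, where $D$ is a polygon or disc with $\overline D\subset\Omega$;
- (iii) the characteristic function of a sector in momentum space.

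Its principal symbol $a(q,v)$ is extended by $a(q,p)=a(q,p/|p|)$. The norm $\|a\|_*$, defined as $\sup|a|$ plus the total variation on $\mathcal B\times S^1$, is finite. By splitting $A$ into real and imaginary parts we may take $a$ real. The terms of $S_1$ are bounded, so $S_m\le C_mS_1$.

The Dirichlet heat kernel is dominated by the free one. At time $1/E$ this gives

$$\sum_{E_n\le E}|\psi_n(x)|^2\le CE\qquad(x\in\Omega). \tag{1}$$

Together with domain monotonicity, (1) shows $cE\le N(E)\le CE$ for $E\ge E_1$.

Fix a real radial $g\in C_c^\infty(\{|x|<1\})$ with $\|g\|=1/2\pi$. Put $\lambda=\sqrt E$, let $\lambda^{-1}\le\sigma\le1$, and for $\rho=(q,p)$ define

$$\varphi_\rho(x)=\sigma^{-1}g\Big(\frac{x-q}\sigma\Big)e^{ip\cdot(x-q)},\qquad H_n(\rho)=|\langle\psi_n,\varphi_\rho\rangle|^2 .$$

By Plancherel's theorem $\int|\varphi_\rho\rangle\langle\varphi_\rho|\,d\rho=1$. The $q$-marginal of $H_n$ is $|\psi_n|^2$ smoothed over a distance $\sigma$. Plancherel's theorem and Bessel's inequality also give

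$$\int|p|^2H_n\,d\rho\le CE\quad(E_n\le E),\qquad \sum_nH_n(\rho)\le1. \tag{2}$$

Appendix A shows that for every $R\ge1$

$$\sum_{E_n\le E}\Big|\langle\psi_n,A\psi_n\rangle-\int aH_n\,d\rho\Big|\le CE\Big(R^{-1}+R^2\big(\sigma+(\sigma\lambda)^{-1/2}\big)\Big). \tag{3}$$

### 2.2 The rate of quantum ergodicity

We begin with the known results. On closed manifolds of negative curvature Zelditch [8] proved $S_m=O((\ln E)^{-m/2})$, and Schubert [9] derived a logarithmic bound from a classical rate of ergodicity. Power laws are known for Hecke eigenfunctions on the modular surface [10] and for quantized parabolic maps [9, 11]. For those maps the convergence can also be arbitrarily slow [11]. Equidistribution can be forced by a random perturbation of the operator [12], but the result is no longer the Laplacian of a billiard.

For ergodic Euclidean billiards a power law is predicted in [13] and supported numerically in [1, 14]. We know of no published upper bound better than the $o(1)$ of [6, 7]. The results on rational polygons [15, 16] concern non-ergodic flows and configuration space.

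In the opposite direction, exceptional sequences exist in almost every stadium [17, 18] and in almost every stretched stadium [19]. These theorems give no lower bound on $S_m$ of the kind proposed in [1]. The count in [2] has also been revised: for the cosine billiard [20] finds the exponent $5/8$ in place of $9/10$.

Our results are the following. Both hold for every choice of eigenbasis and every $m\ge1$.

**Theorem 1.** *There are absolute constants $\alpha,\beta>0$ with this property. Every domain bounded by a $C^1$ Jordan curve is a $C^1$ limit of domains $\Omega$ with $C^{1,\beta}$ boundary and ergodic billiard flow, in which*

$$S_m(E,A)=O(E^{-\alpha})$$

*for every observable $A$.*

**Theorem 2.** *There is an absolute constant $\kappa>0$ with this property. Let $\omega:[1,\infty)\to(0,1]$ be nonincreasing, with $\omega(E)\to0$ and $\omega(E)\ge E^{-1/2}$. Then there is a bounded simply connected domain $\Omega$ with ergodic billiard flow, whose boundary is locally a $C^{1,\beta}$ curve except at one point, such that for all large $E$:*

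*(a) $S_m(E,A)\le C\,\omega(E^\kappa)$ for every observable $A$.*

*(b) For each compact $X\subset\Omega$, at least $c\,\omega(E)N(E)$ of the eigenfunctions with $E_n\le E$ satisfy $\int_X|\psi_n|^2\le CE^{-2}$. Consequently*

$$S_m(E,A)\ge c\,\omega(E)$$

*for every observable of kind (i) or (ii) with $\bar a\ne0$.*

For the observables in (b), the choice $\omega=E^{-\delta}$ gives the behaviour proposed in [1], together with a power-law upper bound. If $\omega=(\ln E)^{-b}$ at large $E$, with any $b>0$, then

$$S_m(E,A)\asymp(\ln E)^{-b}.$$

As in the model of [1], the rate is then of the order of the fraction of exceptional states.

### 2.3 From the classical to the quantum rate

A polygon is an open set bounded by a simple closed polygonal line. We call it *$\Lambda$-regular* if

- it has at most $\Lambda$ sides,
- all its turning angles are at most $2$ in absolute value, and
- sides without a common vertex are at distance at least $1/\Lambda$.

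Its sides then have length at least $1/\Lambda$, and its perimeter is at most $C\Lambda$.

Write $\langle a\rangle_T=T^{-1}\int_0^Ta\circ\Phi_t\,dt$, and let $\bar a^P$ be the mean of $a$ over $P\times S^1$. We call $P$ *$(\varepsilon,T)$-ergodic* if its flow satisfies

$$\int_{P\times S^1}\big|\langle a\rangle_T-\bar a^P\big|\,dq\,dv\le\varepsilon\|a\|_*\qquad\text{for all }a .$$

The next estimate requires no regularity of $\partial\Omega$. The part of $\partial P$ that is not a true wall enters only through its length.

**Proposition 3.** *Let $P\subset\Omega$ be $L$-regular and $(\varepsilon,T)$-ergodic, with $T\ge1$. Put $\Gamma=\partial P\cap\Omega$ and $\eta=\varepsilon+T|\Gamma|+LTE^{-1/6}$. Then*

$$S_1(E,A)\le C\big(|\Omega\setminus P|+\eta^{1/3}\big).$$

*Proof.* We may assume $\eta\le1/100$. Take $\sigma=E^{-1/6}$ and $R=\eta^{-1/3}$. Then

$$\sigma=(\sigma\lambda)^{-1/2}=(\sigma^2\lambda)^{-1}\le1/(100L).$$

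Put $b=a-\bar a^P$, and note that $|\bar a-\bar a^P|\le C|\Omega\setminus P|$. By (3) it suffices to prove

$$\sum_{E_n\le E}\Big|\int bH_n\,d\rho\Big|\le CE\big(|\Omega\setminus P|+R^{-1}+R^2\eta\big). \tag{4}$$

All sums below run over $E_n\le E$. By (1), the region $q\notin P$ contributes at most $CE(|\Omega\setminus P|+L\sigma)$. By (2), the regions $|p|>R\lambda$ and $|p|<1/\sigma$ contribute at most $CE/R^2$ and $C\sigma^{-2}$. There remains

$$\mathcal S=\{q\in P,\ 1/\sigma\le|p|\le R\lambda\},$$

on which we let the unit speed flow of $P$ act with $|p|$ fixed.

*Reflected packets.* If $q$ is further than $10\sigma$ from the vertices, the disc $B(q,\sigma)$ meets at most one side. If it meets none, put $\tilde\varphi_\rho=\varphi_\rho$. Otherwise put

$$\tilde\varphi_\rho(x)=\varphi_\rho(x)-\varphi_\rho(x^*)\qquad\text{on }P\cap B(q,\sigma),$$

and zero elsewhere, where $x^*$ is the mirror image of $x$ in that side. Then $\tilde\varphi_\rho\in H^2(P)\cap H^1_0(P)$.

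Let $u_n=\langle\psi_n,\tilde\varphi_\rho\rangle$ and $\tilde H_n=|u_n|^2$, so that $\sum\tilde H_n\le4$. At a reflection $\tilde\varphi_\rho$ only changes sign. Hence $\tilde H_n$ is continuous along orbits.

Direct differentiation gives

$$\Delta\tilde\varphi_\rho=|p|^2\tilde\varphi_\rho-2i\,p\cdot\nabla_q\tilde\varphi_\rho+\zeta_\rho\quad\text{in }P,\qquad\|\zeta_\rho\|\le C\sigma^{-2},$$

where $\zeta_\rho$ is obtained by applying $\Delta$ to the envelope alone. Since $\psi_n\in H^1_0(\Omega)$, its trace on $\partial P$ vanishes outside $\Gamma$. Green's formula therefore gives

$$\langle\psi_n,\Delta\tilde\varphi_\rho\rangle=-E_nu_n+\beta_n,\qquad\beta_n=\int_\Gamma\overline{\psi_n}\,\partial_\nu\tilde\varphi_\rho\,dy .$$

The derivative $\mathsf X=|p|^{-1}p\cdot\nabla_q$ along the flow thus satisfies

$$\mathsf X\tilde H_n=|p|^{-1}\operatorname{Im}\Big(\overline{u_n}\,\big(\langle\psi_n,\zeta_\rho\rangle-\beta_n\big)\Big). \tag{5}$$

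*Approximate invariance.* Let $f$ be real, with $|f|\le1$, and supported in the part of $\mathcal S$ where $\tilde\varphi_\rho$ is defined. We claim that

$$\sum_n\Big|\int f\,\mathsf X\tilde H_n\,d\rho\Big|\le CRE\big(\sigma+|\Gamma|\big). \tag{6}$$

By Bessel's inequality, the first term of (5) contributes at most

$$C\sigma^{-2}\int_{\mathcal S}|p|^{-1}d\rho\le C\sigma^{-2}R\lambda=CRE\sigma .$$

For the second term we integrate over $\rho$ first:

$$\int f|p|^{-1}\overline{u_n}\beta_n\,d\rho=\int_\Gamma\overline{\psi_n(y)}\,\langle k_y,\psi_n\rangle\,dy,\qquad k_y=\int f|p|^{-1}\,\overline{\partial_\nu\tilde\varphi_\rho(y)}\;\tilde\varphi_\rho\,d\rho .$$

Plancherel's theorem in $p$ gives $\int|\langle\tilde\varphi_\rho,u\rangle|^2d\rho\le C\|u\|^2$ for all $u$. Moreover $|\partial_\nu\tilde\varphi_\rho(y)|\le C|p|/\sigma$, and this quantity vanishes unless $|q-y|<\sigma$. By duality,

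$$\|k_y\|^2\le C\int f^2|p|^{-2}|\partial_\nu\tilde\varphi_\rho(y)|^2d\rho\le CR^2E .$$

By (1) and Bessel's inequality, $\sum_n|\psi_n(y)|\,|\langle k_y,\psi_n\rangle|\le CRE$. Integration over $\Gamma$ proves (6).

*Time averaging.* Let $\mathcal G\subset\mathcal S$ consist of the points whose orbits stay further than $10\sigma$ from the vertices for $0\le t\le T$. The flux into these neighbourhoods of the vertices is at most $CL\sigma$ per unit of time and of momentum area. Hence $|\mathcal S\setminus\mathcal G|\le CR^2E\,LT\sigma$.

Also $\tilde H_n=H_n$ unless $q$ is within $\sigma$ of $\partial P$. So for each $t\in[0,T]$ we may replace $\int_{\mathcal S}bH_n$ by $\int_{\Phi_t\mathcal G}b\tilde H_n$, with a total error of at most $CR^2E\,LT\sigma$. Since the flow preserves measure,

$$\int_{\Phi_t\mathcal G}b\tilde H_n=\int_{\mathcal G}(b\circ\Phi_t)\tilde H_n+\int_0^t\!\!\int f_{s,t}\,\mathsf X\tilde H_n\,d\rho\,ds,\qquad f_{s,t}=(\chi_{\mathcal G}\cdot b\circ\Phi_t)\circ\Phi_{-s}.$$

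Average over $t$, take absolute values and sum over $n$. The first term gives at most $4\int_{\mathcal S}|\langle b\rangle_T|\le CR^2E\varepsilon$. By (6) the second gives at most $CRET(\sigma+|\Gamma|)$. This proves (4). ∎

## 3 Billiards with a controlled rate

The construction rests on the following statement. Here and below $\Lambda$ is large in terms of the fixed disc and square.

**Proposition 4.** *There is an absolute constant $M$ with this property. To every $\Lambda$-regular polygon $P$ one can attach, on the outside of its sides, disjoint isosceles triangles with base angles at most $1/\Lambda$ and total base length at most $\Lambda^{-2}$. This can be done so that the new polygon $P'$ is $\Lambda^M$-regular and $(\Lambda^{-1},\Lambda^M)$-ergodic, with sides shorter than $1/\Lambda$.*

The essential point is that all bounds are polynomial in $\Lambda$. Ergodic polygons are known to be abundant [21, 22], but Proposition 3 needs this quantitative form.

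The proof uses several known ideas. Random reflection laws produced by a microstructured wall are studied in [23, 24], and the associated walks in [25]. Comparing motion among random scatterers with a Markov process until the first recollision goes back to Gallavotti [26]. Lemma 5 is a weak Poincaré inequality in the sense of [27], and section 3.4 uses successive approximation in the spirit of Anosov and Katok [28].

### 3.1 Random grooves

Put

$$r=\Lambda^{-20},\quad\tau=r/100,\quad n=\lceil r^{-34}\rceil,\quad\delta=r^4n^{-6},\quad w=r\delta .$$

Divide each side of $P$ into equal *cells* of length between $\delta$ and $2\delta$. To each cell attach a *groove*, that is, an isosceles triangle with base length $2w$. The centre $u$ of its base is uniformly distributed among the points at distance at least $2w$ from the ends of the cell. Its base angle $s$ is uniform in $[\tau,2\tau]$. All these variables are independent, and $\xi$ denotes their collection.

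For every $\xi$ the result is a polygon $P_\xi$. It has at most $C\Lambda/\delta$ sides, each shorter than $4\delta$, and nonadjacent sides are at distance at least $cw$. The bases have total length at most $C\Lambda r$. Thus the geometric assertions of Proposition 4 hold with $M=4200$.

Let $\Sigma$ be the set of oriented chords of $P$. It carries the flux measure $\mu$, for which $dq\,dv=d\mu\,dt$, and $c\le\mu(\Sigma)\le C\Lambda$. The motion in $P_\xi$ takes each chord $z$ to the next chord $F_\xi z$. The map $F_\xi$ preserves $\mu$, and $F_\xi z$ depends only on the groove in the cell where $z$ ends.

The apex angle of a groove exceeds $\pi/2$, so a ray entering it is reflected once or twice before it leaves. Given the incoming ray, the outgoing direction is one of four functions of $s$, with derivative $\pm2$ or $\pm4$. Hence, for any set $\Theta$ of directions,

$$\mathbb P\big(z\text{ enters the groove and leaves with direction in }\Theta\big)\le2|\Theta|/\tau. \tag{7}$$

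Call a line, or a chord on it, *$\varrho$-regular* if the line stays at distance at least $\varrho$ from all vertices of $P$ and makes an angle of at least $\varrho$ with all sides. For $\varrho\le r$ we use three elementary facts.

- **(R1)** A line that stays within $\varrho/2$ of a $\varrho$-regular line throughout $\mathcal B$ meets the same sides in the same order. Indeed, the strip of half-width $\varrho$ contains no vertex, so each side meeting it crosses it completely.
- **(R2)** A $\varrho$-regular chord has length at least $c\varrho$.
- **(R3)** The chords that are not $\varrho$-regular have measure at most $C\Lambda^2\varrho$. Their lines have measure at most $C\Lambda\varrho$, and each line carries at most $\Lambda$ chords.

### 3.2 The Markov chain

Choosing $\xi$ afresh at every collision defines a Markov chain on $\Sigma$. Its transition operator $Kf=\mathbb E\,f\circ F_\xi$ preserves $\mu$. Put

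$$\mathcal D(f)=\mathbb E\int|f\circ F_\xi-f|\,d\mu .$$

**Lemma 5.** *For real $f$ with $|f|\le1$ there is a constant $f_0$ such that*

$$\int|f-f_0|\,d\mu\le r^{-16}\mathcal D(f)+C\Lambda r .$$

*Proof.* We use the following observation twice. Let $X_1,\dots,X_N$, with $N\ge2$, be sets of measure at least $m$ that form the vertices of a connected graph. Suppose $\int_{X_i\times X_j}|f(x)-f(y)|\le\eta$ for every edge. The means of $f$ on neighbouring sets then differ by at most $\eta/m^2$. So, with $f_0$ the mean on $X_1$,

$$\frac1{|X_i|}\int_{X_i}|f-f_0|\le N\eta/m^2\qquad\text{for all }i. \tag{8}$$

*Step 1: a layer behind the wall.* For each side use coordinates in which it lies on the $x$-axis with $P$ below. Let $Q$ be the union, over all sides, of the points $q=(x,y)$ with $0<y<w\tau/2$ and $x$ in a cell, at distance at least $3w$ from its ends. Give $Q$ the measure $d\nu=dq/(w\tau)$.

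For $q\in Q$ and $r/5\le|\theta|\le\pi-r/5$, consider the line through $q$ with direction $\theta$. It carries a chord with an endpoint in the cell below $q$. Let $f(q,\theta)$ be the value of $f$ on this chord, oriented in the direction $\theta$.

Given $q$ and $s$, the choice $u=x+w-y\cot s$ is admissible and puts $q$ on the left face of the groove. If $r/4\le\theta\le\pi-r/4$, the ray arriving at $q$ with direction $\theta$ is reflected into direction $2s-\theta$. Both rays are steeper than the faces, so no other reflection occurs.

On this face $d\mu=\sin(\theta-s)\,d\ell\,d\theta$, where $\ell$ is arc length. Further, $dq=\sin s\,du\,d\ell$, and $(u,s)$ has density at least $1/(2\delta\tau)$. Since $\sin(\theta-s)\ge cr$ and $w=r\delta$, we obtain

$$\int_Q\int_\tau^{2\tau}\int_{r/4}^{\pi-r/4}|f(q,\theta)-f(q,2s-\theta)|\,d\theta\,ds\,d\nu\le Cr^{-1}\mathcal D(f). \tag{9}$$

The cell size $\delta$ has cancelled.

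*Step 2: independence of the direction.* Let $V=\{r/2\le|\theta|\le\pi-r/2\}$. Cover $[r/3,\pi-r/3]$ by consecutive intervals $I_i$ of length $\tau/2$. Join $I_i$ to $-I_j$ when $i-j\in\{5,6\}$.

Every pair in $I_i\times(-I_j)$ then has the form $(\theta,2s-\theta)$ with $s\in[\tau,2\tau]$. All intervals meeting $V$ lie in one component of this graph. Applying (8) for each $q$, and then (9), we get a function $G$ with $|G|\le1$ and

$$\int_Q\int_V|f(q,\theta)-G(q)|\,d\theta\,d\nu\le Cr^{-4}\mathcal D(f). \tag{10}$$

*Step 3: the two ends of a chord.* Let $W$ be the set of pairs $(q,q')\in Q\times Q$ that lie behind the two ends of one chord $z$, on its line, with direction in $V$ at both ends. For such a pair,

$$|G(q)-G(q')|\le|G(q)-f(z)|+|f(z)-G(q')|.$$

If $q$ and the direction are fixed, $q'$ lies in a segment of length at most $Cw\tau/r$. Polar coordinates about $q$, respectively $q'$, and (10) give

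$$\int_W|G(q)-G(q')|\,d\nu\,d\nu\le Cr^{-5}\mathcal D(f). \tag{11}$$

*Step 4: connectivity.* Divide the sides into closed arcs of length between $r^3$ and $2r^3$. There are at most $r^{-4}$ arcs, and the part of $Q$ above each has measure at least $r^3/4$.

Join two arcs if an $r$-regular chord runs between them. By (R2), the line through any two points of $Q$ above these arcs stays within $Cr^2$ of the line of that chord. By (R1) the pair lies in $W$.

Call an arc a *core arc* if it is at distance at least $10r$ from the ends of its side. We show that all core arcs lie in one component.

Let $x$ be a point of a core arc, and consider the lines through $x$ within an angle $1/10$ of the normal. They miss the ends of the side by at least $9r$. All other vertices are at distance at least $1/\Lambda$ from $x$, so regularity excludes directions of total measure at most $C\Lambda^2r$. Hence some $r$-regular chord starts at $x$. Taking for $x$ the common end of two core arcs shows that the core arcs of one side lie in one component.

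Now consider a vertex. Choose a line through it, within $1/10$ of the interior bisector, that misses all other vertices by $200r$ and makes an angle of at least $r$ with every side. The same count shows that this is possible. Take the two points on the adjacent sides at distance $100r$ from the vertex, and the chords from them parallel to this line.

These two chords are $r$-regular, and their lines miss every vertex by at least $40r$. The strip between them contains only the one vertex, so they end on the same side, in core arcs. Thus adjacent sides belong to the same component.

Let $Q_0$ be the part of $Q$ above the core arcs. By (8) and (11) there is $f_0\in[-1,1]$ with

$$\int_{Q_0}|G-f_0|\,d\nu\le C\Lambda r^{-15}\mathcal D(f). \tag{12}$$

*Step 5: conclusion.* Consider the chords that end at an angle of at least $r$ with the wall, at distance at least $11r$ from the ends of the side and at least $4w$ from the ends of the cell. The remaining chords have measure at most $C\Lambda r$.

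The continuation of each such chord crosses $Q_0$ in a segment of length at least $w\tau/2$. Since $dq\,d\theta=d\mu\,dt$, the integral of $|f-f_0|$ over these chords is at most

$$2\int_{Q_0}\int_V|f(q,\theta)-f_0|\,d\theta\,d\nu .$$

Now (10) and (12) prove the lemma. ∎

Let $z_0,z_1,\dots$ be the stationary chain, and let $h$ be real with $|h|\le1$ and $\int h\,d\mu=0$. Put $f_m=m^{-1}\sum_{i<m}K^ih$. Then $|f_m-Kf_m|\le2/m$, so by the Cauchy–Schwarz inequality

$$\mathcal D(f_m)^2\le2\mu(\Sigma)\int f_m(f_m-Kf_m)\,d\mu\le4\mu(\Sigma)^2/m .$$

As $f_m$ has mean zero, Lemma 5 gives

$$\mu(\Sigma)^{-1}\int|f_m|\,d\mu\le4r^{-16}m^{-1/2}+C\Lambda r .$$

Expanding the square, we conclude that

$$\mathbb E\Big(\frac1n\sum_{i<n}h(z_i)\Big)^2\le\frac2{n^2}\sum_{m=1}^n\frac m{\mu(\Sigma)}\int hf_m\,d\mu\le C\Lambda r. \tag{13}$$

### 3.3 Recollisions

To return to a fixed polygon we must bound the probability of visiting a cell twice.

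**Lemma 6.** *The probability that two of $z_0,\dots,z_{n-1}$ end in the same cell is at most $C\Lambda^2r$.*

*Proof.* Put $\varrho=r/n$. By (R3) and stationarity, all $n$ chords are $\varrho$-regular except with probability $C\Lambda^2r$.

For cells $I,I'$ and $l\le n$, let $\Theta(I,I',l)$ be the set of initial directions of those orbits of the ungrooved polygon $P$ that start in $I$, consist of $l$ chords, all $\varrho$-regular, and end in $I'$.

Suppose two such directions differ by at most $c\varrho/n$. The unfolded orbits have length at most $Cn$ and start within $2\delta$ of each other. Applying (R1) successively, we see that they meet the same sides. Their unfolded endpoints therefore lie in the same image of $I'$. By (R2), the directions differ by at most $C\delta/\varrho$. It follows that

$$|\Theta(I,I',l)|\le Cn\delta/\varrho^2. \tag{14}$$

Now suppose that all chords are regular and that $z_i,z_j$ end in the same cell $I'$, with $i<j$. Let $m\in(i,j]$ be the last index for which $z_m$ emerges from a groove, and let $I$ be the cell in which $z_{m-1}$ ends. Then the direction of $z_m$ lies in $\Theta(I,I',j-m+1)$. This set is determined by $z_0,\dots,z_{m-1}$, so (7) bounds the probability by $2|\Theta|/\tau$.

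If there is no such $m$, then $z_{i+1}$ starts in $I'$ and its direction lies in $\Theta(I',I',j-i)$. Under the stationary law, the direction of a chord has conditional density at most $1/2$ given its starting point. So the same bound holds.

Summing (14) over $i,j,m$ gives $Cn^4\delta/(\tau\varrho^2)\le Cr$. ∎

*Proof of Proposition 4.* Choose $\xi$ at random and $z_0$ from the normalized measure $\mu$. The orbit $F_\xi^iz_0$ can be coupled to the chain until a cell is visited twice: assign to each cell the groove drawn at its first visit. Put $\mathcal M_\xi h=n^{-1}\sum_{i<n}h\circ F_\xi^i$. By (13) and Lemma 6,

$$\mathbb E\int|\mathcal M_\xi h|\,d\mu\le C\Lambda\big((\Lambda r)^{1/2}+\Lambda^2r\big)\le C\Lambda^{-17/2}. \tag{15}$$

Partition $\mathcal B\times S^1$ into at most $C\Lambda^6$ boxes $U$ with sides at most $\Lambda^{-2}$. Let $h_U(z)$ be the integral of $\chi_U-\overline{\chi_U}^P$ along $z$. These functions are uniformly bounded and have mean zero. By (15) we can fix $\xi$ with

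$$\sum_U\int|\mathcal M_\xi h_U|\,d\mu\le C\Lambda^{-2}.$$

Set $P'=P_\xi$ and $T=\Lambda^M$.

Let $\|a\|_*\le1$. Replacing $a$ by its averages on the boxes changes it by at most $C\Lambda^{-2}$ in $L^1$. Let $b$ be this step function minus its mean over $P\times S^1$, extended by zero to the grooves. Let $h(z)$ be the integral of $b$ along $z$. Then $\int|\mathcal M_\xi h|\,d\mu\le C\Lambda^{-2}$. Moreover

$$h-\mathcal M_\xi h=k-k\circ F_\xi,\qquad k=\sum_{i<n}\Big(1-\frac{i+1}n\Big)h\circ F_\xi^i,\qquad|k|\le Cn .$$

So $|T\langle b\rangle_T|$ is at most $Cn$ plus the sum of $|\mathcal M_\xi h|$ over the chords begun during $[0,T]$. The Liouville integral of that sum is $T\int|\mathcal M_\xi h|\,d\mu$. Hence

$$\int_{P'\times S^1}\big|\langle a\rangle_T-\bar a^{P'}\big|\le C\big(\Lambda^{-2}+n/T+|P'\setminus P|\big)\le\Lambda^{-1}.\qquad∎$$

### 3.4 Billiards with a power law

To obtain a differentiable boundary in the limit, we round the corners before cutting new grooves.

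**Lemma 7.** *There is an absolute $M_1\ge1$ with this property. A $\Lambda$-regular polygon can be enlarged, by attaching triangles along pieces of total length at most $\Lambda^{-2}$, to a $\Lambda^{M_1}$-regular polygon with turning angles at most $2\Lambda^{-1/4}$. Near a vertex with turning angle $J$, directions change by $O(|J|)$ and lengths by a factor $e^{O(|J|)}$.*

*Proof.* Let $\ell\le1/(10\Lambda)$. At each vertex consider the two adjacent boundary pieces of length $\ell$.

At a reflex vertex, fill in the triangle they span. At a convex vertex, attach to each piece a triangle with base angle $J/2$ at the vertex and $J/4$ at the other end. The new boundary then passes straight through the old vertex.

The new turning angles are at most $3|J|/4$, and the new sides have length comparable to $\ell$. The number of sides grows at most fourfold. The result is $C_0/\ell$-regular, with an absolute $C_0\ge1$.

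Carry this out $\lceil\ln\Lambda\rceil$ times, with $\ell=\Lambda^{-4}(10C_0)^{-i}$ in round $i=0,1,\dots$. The replaced lengths and the changes of direction are bounded by geometric series, and $(3/4)^{\ln\Lambda}\le\Lambda^{-1/4}$. ∎

Start from a $\Lambda_0$-regular polygon $P_0$, with $\Lambda_0$ large. Put $\gamma=8M_1M$ and $\Lambda_{k+1}=\Lambda_k^\gamma$. Stage $k$ turns $P_k$ into $P_{k+1}\supset P_k$ in two steps:

1. apply Lemma 7 with $\Lambda=\Lambda_k^4$;
2. apply Proposition 4 with $\Lambda=\Lambda_k^{4M_1}$.

The result has these properties.

- **(P1)** $P_{k+1}$ is $\Lambda_{k+1}^{1/2}$-regular and $(\Lambda_k^{-1},\Lambda_{k+1}^{1/2})$-ergodic. Its turning angles are at most $2/\Lambda_k$, and its sides are shorter than $1/\Lambda_k$.
- **(P2)** The removed boundary length and the added area are at most $C\Lambda_k^{-2}$. All added points, and all points of $\partial P_k$, lie within $C\Lambda_k^{-2}$ of $\partial P_{k+1}$.

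Let $\Omega=\bigcup_kP_k$. As an increasing union of simply connected domains, it is simply connected. By (P2), the set $\Gamma_k=\partial P_k\cap\Omega$ has length at most $C\Lambda_k^{-2}$.

A convergent sequence of points $x_i\in\partial P_i$ cannot have its limit in any $P_k$. So (P2) also shows that every point of $\partial P_k$ is within $C\Lambda_k^{-2}$ of $\partial\Omega$.

*The boundary.* Parametrize $\partial P_k$ by piecewise affine maps $c_k$ from the circle to $\mathbb C$, changing the map only on the replaced pieces. If $J_k$ is the largest turning angle of $P_k$ in absolute value, then

$$|\ln(c_{k+1}'/c_k')|\le C(J_k+\Lambda_k^{-1}).$$

Thus $c_k$ and $c_k'$ converge uniformly, and the speeds stay bounded above and below.

Two parameters at distance $t<c/\Lambda_k$ lie on equal or adjacent sides of $P_k$. Their limiting tangent directions therefore differ by at most $C/\Lambda_{k-1}$. Taking $k$ maximal bounds this by $Ct^\beta$, with $\beta=\gamma^{-2}$.

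Two distinct parameters lie on nonadjacent sides of $P_k$ for large $k$. Their images are then at least $1/\Lambda_k$ apart, and afterwards they move by at most $C\Lambda_k^{-2}$. So the limit curve is simple.

It is thus a $C^{1,\beta}$ Jordan curve, and it bounds $\Omega$. Its tangent differs from that of $\partial P_0$ by at most $C(J_0+\Lambda_0^{-1})$. Taking for $P_0$ a fine polygon inscribed in a given $C^1$ curve, and $\Lambda_0$ large, gives the approximation claimed in Theorem 1.

*Ergodicity.* Apart from the countably many vertices that occur in the construction, a point of $\partial P_k\setminus\Gamma_k$ is never modified. There the tangent of $\partial\Omega$ is the side of $P_k$. Hence the flows of $\Omega$ and $P_k$ agree up to time $T$, outside a set of measure at most

$$C(|\Omega\setminus P_k|+T|\Gamma_k|).$$

It follows that the flow of $\Omega$ is defined almost everywhere and preserves Liouville measure. For $T_k=\Lambda_k^{1/2}$ the exceptional measure tends to zero. By (P1), $\langle a\rangle_{T_k}\to\bar a$ in $L^1(\Omega\times S^1)$ for every Lipschitz $a$. By the mean ergodic theorem the flow is ergodic.

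*The rate.* Given a large $E$, choose $k$ with

$$\Lambda_{k+1}^{12}\le E<\Lambda_{k+2}^{12}=\Lambda_k^{12\gamma^2}.$$

Apply Proposition 3 to $P_{k+1}$, with $L=T=\Lambda_{k+1}^{1/2}$ and $\varepsilon=\Lambda_k^{-1}$. Then $\eta\le C/\Lambda_k$, so

$$S_1(E,A)\le C\big(|\Omega\setminus P_{k+1}|+\Lambda_k^{-1/3}\big),\qquad\Lambda_k>E^{1/(12\gamma^2)}. \tag{16}$$

Since $|\Omega\setminus P_{k+1}|\le C\Lambda_{k+1}^{-2}$, Theorem 1 follows with $\alpha=1/(36\gamma^2)$. ∎

### 3.5 Billiards with a prescribed slow rate

We now add a chain of rooms joined by narrow corridors. Rooms and passages are a classical source of spectral examples, and Marklof [29] used a related geometry to study eigenfunctions escaping to infinity. Here each room confines eigenfunctions up to a chosen energy and takes part in the equidistribution at higher energies.

The rooms are the squares

$$R_j=(x_j,x_j+\ell_j)\times(-\ell_j/2,\ell_j/2),\qquad x_j=4-2^{2-j},\qquad2^{-j}\le\ell_j\le\tfrac54\,2^{-j}.$$

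They accumulate at the point $(4,0)$. Put $\ell_0=1$, $P_0=R_0$ and $j_0=0$, and define

$$\hat E_k=\Lambda_k^{1/5},\qquad j_{k+1}=\max\{j\ge0:4^{-j}\ge\omega(\hat E_k)\}.$$

The sequence $j_k$ is nondecreasing and unbounded.

*The construction.* At the beginning of stage $k$ we attach the rooms with $j_k<j\le j_{k+1}$, if there are any. Each is joined to its left neighbour by a horizontal corridor of width $\Lambda_k^{-3}$, at a height within $1/\Lambda_k$ of the axis. Since $\omega(E)\ge E^{-1/2}$, these rooms have side at least $\Lambda_k^{-1/20}$. They and the gaps between them are therefore much larger than all subsequent modifications.

Near the axis the right wall of room $j_k$ is a nearly vertical graph, because its direction has changed by at most $C\sum\Lambda_i^{-1}$. So the first corridor can be made to end on a side of $P_k$, at distance at least $1/(4\Lambda_k)$ from its vertices. The enlarged polygon is $\Lambda_k^4$-regular, and the stage continues with the two steps of section 3.4.

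Property (P1) is unchanged, and (P2) holds with the new rooms left out of the added set. The boundary argument applies locally away from $(4,0)$. The proofs of ergodicity and of (16) are unchanged.

It remains to choose the lengths. For the first room $j=j_k+1$ attached at a stage $k$, we choose $\ell_j$ so that

$$\Big|\frac1{E'}-\frac1{E''}\Big|\ge\hat E_k^{-4} \tag{17}$$

for all eigenvalues $E'\le\hat E_k$ of $R_j$ and all eigenvalues $E''$ of $P_k$. For the other rooms we take $\ell_j=2^{-j}$.

Such a choice exists. Only $E''\le2\hat E_k$ can violate (17), so at most $C\hat E_k^2$ pairs are involved. Since $1/E'$ is proportional to $\ell_j^2$, each pair excludes a set of values of $\ln\ell_j$ of measure at most $C\hat E_k^{-3}$. The total is less than $\ln(5/4)$.

*The upper bound.* We have

$$|\Omega\setminus P_{k+1}|\le C(4^{-j_{k+1}}+\Lambda_{k+1}^{-2})\le C\omega(\hat E_k),$$

and also $\Lambda_k^{-1/3}\le\hat E_k^{-1/2}\le\omega(\hat E_k)$. In (16), $\hat E_k>E^\kappa$ with $\kappa=1/(60\gamma^2)$. This proves part (a).

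*The lower bound.* Let $\hat E_{i-1}\le E<\hat E_i$, and put $j=j_i+1$. Then

$$|R_j|\ge\omega(\hat E_{i-1})/4\ge\omega(E)/4 .$$

This room is the first one attached at some stage $k\ge i$. Consider the disjoint union

$$\Omega_0=P_k\cup\bigcup_{l\ge j}R_l\subset\Omega .$$

By (P2), every point of $\Omega\setminus\Omega_0$ lies within $C\Lambda_k^{-2}$ of $\partial\Omega$. Write $\mathsf G_U$ for the inverse Dirichlet Laplacian of $U$, extended by zero. Appendix B gives

$$\|\mathsf G_\Omega-\mathsf G_{\Omega_0}\|\le C\Lambda_k^{-1}=C\hat E_k^{-5}. \tag{18}$$

Since $|R_j|E\ge\sqrt E/4$, the square $R_j$ has at least $c\,\omega(E)E$ eigenvalues $E'\le E/2$ when $E$ is large. By the min-max principle and (18), they correspond to distinct indices $n$ with

$$|1/E_n-1/E'|\le C\hat E_k^{-5}.$$

In particular $E_n\le E$ for these indices.

By (17), $1/E_n$ is at distance at least $\hat E_k^{-4}/2$ from the spectrum of $\mathsf G_{P_k}$. On the other hand, $\mathsf G_{\Omega_0}$ is a direct sum with $\mathsf G_{P_k}$ as one summand. So (18) gives

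$$\big\|(\mathsf G_{P_k}-E_n^{-1})(\psi_n|_{P_k})\big\|\le C\hat E_k^{-5}.$$

Therefore

$$\|\psi_n\|_{L^2(P_k)}\le C/\hat E_k\le C/E .$$

Every compact subset of $\Omega$ lies in $P_k$ once $E$ is large. For an observable of kind (i) or (ii), the expectation values of these states are thus $O(E^{-2})$. If $\bar a\neq0$, each of them contributes at least $(|\bar a|/2)^m$ to the sum defining $S_m$. This proves part (b) and completes the proof of Theorem 2. ∎

## 4 Summary

We have shown that ergodic Euclidean billiards with a power-law rate of quantum ergodicity exist, and that they are dense among $C^1$ Jordan domains. The bound holds for observables in position, momentum and phase space, in every eigenbasis. It follows by combining a wave packet estimate for polygons with a random modification that makes any regular polygon nearly ergodic in polynomial time.

With a chain of rooms, the fraction of exceptional eigenfunctions can be made to decrease as slowly as desired, at all large energies. The conclusion of [1] that ergodicity alone gives nothing beyond $S_1=o(1)$ is therefore a theorem for tables whose boundary is $C^{1,\beta}$ away from one point. For rates such as $(\ln E)^{-b}$ we obtain the order of $S_m$ exactly.

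Several questions remain open. Our $\alpha$ is effective but smaller than $10^{-10}$, far from the conjectured $1/4$. For $\omega=E^{-\delta}$ the two exponents in Theorem 2 differ by the factor $\kappa$. The construction also needs infinitely many boundary scales, so it does not settle either question for piecewise $C^\infty$ tables such as the stadium or the cardioid.

## Appendix

### A Expectation values and wave packets

We prove (3). Put $e_\rho=(A-a(\rho))\varphi_\rho$. The resolution of the identity gives

$$\langle\psi_n,A\psi_n\rangle-\int aH_n\,d\rho=\int\langle\psi_n,e_\rho\rangle\langle\varphi_\rho,\psi_n\rangle\,d\rho ,$$

and only $q$ within $\sigma$ of $\Omega$ contributes.

The $L^2(d\rho)$ norm of $\langle\psi_n,e_\rho\rangle$ is at most $\|A\|+\sup|a|$. By (2) and the Cauchy–Schwarz inequality, the region $|p|>R\lambda$ therefore contributes at most $C/R$ for each $n$.

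In the remaining region, Bessel's inequality bounds the sum over $n$ by $\int_{|p|\le R\lambda}\|e_\rho\|\,d\rho$. We estimate $\|e_\rho\|$ using

$$\|(x-q)\varphi_\rho\|\le C\sigma,\qquad\|(-i\nabla-p)\varphi_\rho\|\le C/\sigma .$$

For kind (i), we may assume $\sigma|p|\ge1$. The frequencies $k$ with $|k-p|>|p|/4$ carry a part of $\varphi_\rho$ of norm at most $C/(\sigma|p|)$. For $|k-p|\le|p|/2$, the symbol of $A-a(q,p)$ has the form

$$b_1\cdot(x-q)+b_2\cdot(k-p)/|p|+b_3/|p|,$$

with $b_1,b_2,b_3$ bounded in the class of symbols of order zero. The $L^2$ boundedness of such operators gives $\|e_\rho\|\le C(\sigma+(\sigma|p|)^{-1})$.

For kind (ii), $e_\rho=0$ unless $q$ is within $\sigma$ of $\partial D$.

For kind (iii), let $d$ be the distance from $p$ to the boundary of the sector. Then

$$\|e_\rho\|\le C\min(1,(\sigma d)^{-1})\le C(\sigma d)^{-1/2}.$$

In each case integration gives at most $CR^2E(\sigma+(\sigma\lambda)^{-1/2})$, which proves (3).

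### B Comparison of resolvents

Let $\Omega\subset\mathcal B$ be simply connected, and let $\Omega_0\subset\Omega$ be open. Suppose every point of $\Omega\setminus\Omega_0$ is within $d$ of $\partial\Omega$. We show that

$$\|\mathsf G_\Omega-\mathsf G_{\Omega_0}\|\le C\sqrt d .$$

The kernel of the difference is symmetric and nonnegative. By Schur's test its norm is at most $\sup(\mathsf G_\Omega1-\mathsf G_{\Omega_0}1)$. The function $\mathsf G_\Omega1$ is half the mean exit time of Brownian motion from $\Omega$. By the strong Markov property, the supremum is at most that of $\mathsf G_\Omega1$ over $\Omega\setminus\Omega_0$.

We use Beurling's estimate [30, §3.8]. In a simply connected plane domain, Brownian motion started within $d$ of the boundary reaches distance $\varrho\ge d$ from its starting point before exiting with probability at most $C(d/\varrho)^{1/2}$.

Once it has reached distance $\varrho$, the mean time to reach distance $2\varrho$ is at most $C\varrho^2$. Summing over dyadic $\varrho$ between $d$ and the diameter of $\mathcal B$ bounds the mean exit time by

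$$Cd^2+C\sum_\varrho(d/\varrho)^{1/2}\varrho^2\le C\sqrt d .$$

## References

1. A. Bäcker, R. Schubert, P. Stifter, On the rate of quantum ergodicity in Euclidean billiards, arXiv:chao-dyn/9709030.
2. A. Bäcker, R. Schubert, P. Stifter, On the number of bouncing ball modes in billiards, J. Phys. A 30 (1997) 6783.
3. A. I. Shnirelman, Uspekhi Mat. Nauk 29 (1974) 181.
4. S. Zelditch, Duke Math. J. 55 (1987) 919.
5. Y. Colin de Verdière, Commun. Math. Phys. 102 (1985) 497.
6. P. Gérard, E. Leichtnam, Duke Math. J. 71 (1993) 559.
7. S. Zelditch, M. Zworski, Commun. Math. Phys. 175 (1996) 673.
8. S. Zelditch, On the rate of quantum ergodicity I, Commun. Math. Phys. 160 (1994) 81.
9. R. Schubert, Upper bounds on the rate of quantum ergodicity, arXiv:math-ph/0503045.
10. W. Luo, P. Sarnak, Publ. Math. IHÉS 81 (1995) 207.
11. J. Marklof, Z. Rudnick, Quantum unique ergodicity for parabolic maps, Geom. Funct. Anal. 10 (2000) 1554.
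12. S. Chatterjee, J. Galkowski, Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic, J. Spectr. Theory 8 (2018).
13. B. Eckhardt, S. Fishman, J. Keating, O. Agam, J. Main, K. Müller, Phys. Rev. E 52 (1995) 5893.
14. A. H. Barnett, Asymptotic rate of quantum ergodicity in chaotic Euclidean billiards, arXiv:math-ph/0512030.
15. J. Marklof, Z. Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, J. Spectr. Theory 2 (2012) 107.
16. K. Hippi, S. Mikkelsen, Quantum mixing for eigenfunctions of rational polygons in configuration space, arXiv:2608.11728.
17. A. Hassell, Ergodic billiards that are not quantum unique ergodic, arXiv:0807.0666.
18. H. Li, X. Liu, Physical-space scarring in generic Bunimovich stadia, arXiv:2606.02426.
19. Z. Li, M. Zworski, Bouncing-ball modes in ergodic billiards, arXiv:2609.36501.
20. S. Löck, A. Bäcker, R. Ketzmerick, Coupling of bouncing-ball modes to the chaotic sea and their counting function, arXiv:1110.6307.
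21. S. Kerckhoff, H. Masur, J. Smillie, Ann. of Math. 124 (1986) 293.
22. OpenAI, Ergodicity of triangular billiards with an irrational angle, preprint (2026).
23. S. Cook, R. Feres, Random billiards with wall temperature and associated Markov chains, arXiv:1202.2387.
24. O. Angel, K. Burdzy, S. Sheffield, Deterministic approximations of random reflectors, arXiv:1203.0801.
25. F. Comets, S. Popov, G. Schütz, M. Vachkovskaia, Billiards in a general domain with random reflections, arXiv:math/0612799.
26. G. Gallavotti, Phys. Rev. 185 (1969) 308.
27. M. Röckner, F.-Y. Wang, J. Funct. Anal. 185 (2001) 564.
28. D. V. Anosov, A. B. Katok, Trans. Moscow Math. Soc. 23 (1970) 1.
29. J. Marklof, Quantum leaks, arXiv:math-ph/0503066.
30. G. F. Lawler, *Conformally Invariant Processes in the Plane*, Amer. Math. Soc. (2005).
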